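\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,enumitem}
\usepackage[margin=2.2cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{Prop}[thm]{Proposition}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\HH}{\mathbb H}
\newcommand{\F}{\mathbb F}
\newcommand{\E}{\mathbb E}
\newcommand{\pp}{\mathfrak p}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\tr}{\operatorname{tr}}

\begin{document}

\title[Sharp inequalities on matrix spaces]{Sharp Sobolev and Fourier restriction inequalities on matrix spaces of arbitrary rank}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Lieb's sharp Hardy--Littlewood--Sobolev inequality and its analogues on the Heisenberg groups are attached to Lie groups of real rank one. We prove the corresponding theorem in arbitrary rank for square real, complex and quaternionic matrices, for complex symmetric matrices and for quaternionic skew-Hermitian matrices, with $|\det\xi|$ in place of $|\xi|$. For every exponent at which the quadratic form is nonnegative, we find the best constant and all optimizers, and we prove a quadratic stability estimate. The continuous range of exponents gives the sharp Sobolev inequality for Stein's complementary series. The remaining exponents give sharp Fourier restriction inequalities for the varieties of matrices of fixed rank, including exponents which are not even integers. The proof adapts the center of mass and second variation argument which shows that threshold Brezis--Nirenberg problems have no minimizer.
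\end{abstract}

\maketitle

\section{Introduction and main results}

\subsection{Background}
For $0<s<N/2$, Lieb \cite{Lieb} found the best constant and the optimizers of the inequality
\begin{equation}\label{eq:lieb}
\int_{\R^N}|2\pi\xi|^{2s}|\widehat u(\xi)|^2d\xi\geq\mathcal S\,\|u\|_{\frac{2N}{N-2s}}^2
\end{equation}
and of its dual, the Hardy--Littlewood--Sobolev inequality. The left-hand side of \eqref{eq:lieb} is the invariant form of a complementary series representation of $SO(N+1,1)$, and each simple Lie group of real rank one has an inequality of this kind. The sharp constants for the other rank one complementary series were determined by Frank and Lieb \cite{FL1} on the Heisenberg group, and by Christ, Liu and Zhang \cite{CLZ1,CLZ2} on its quaternionic and octonionic versions. Quadratic remainder terms go back to Bianchi and Egnell \cite{BE}; see \cite{Carlen} for the dual inequality and \cite{Yang} for recent work on groups of Heisenberg type.

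In higher rank, the basic counterpart of the left-hand side of \eqref{eq:lieb} was discovered by Stein \cite{Stein} in 1967. On the space of complex $r\times r$ matrices, the form
\begin{equation}\label{eq:stein}
\int|\det\xi|^{2s}|\widehat u(\xi)|^2d\xi,\qquad 0<s<1,
\end{equation}
is invariant under a fractional linear action of $SL_{2r}(\C)$. These representations and their real and quaternionic versions are among the building blocks of the unitary dual of the general linear group \cite{Vogan}. Beyond the range in \eqref{eq:stein} there are finitely many further unitary representations, realized on matrices of lower rank \cite{Sahi,Zhang,BSZ}. Each of them comes with an invariant $L^q$ estimate, which is a Sobolev inequality in the first case and a Fourier restriction inequality in the second. Analytic interpolation proves these estimates with some constant.

The problem considered here is to find their best constants and optimizers, that is, to extend Lieb's theorem to these representations. The extension of the rank one Sobolev inequalities to other flag manifolds was suggested by {\O}rsted \cite{Orsted}. To our knowledge, the best Sobolev constant for \eqref{eq:stein} has not been determined for any $r\geq2$ and any $s$. On the restriction side, the classical sharp results, such as those of Foschi \cite{Foschi}, require $q$ to be an even integer. The recent sharp Hausdorff--Young inequalities on semisimple groups \cite{WY} hold in any rank, but they concern the regular representation and not these estimates.

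Our starting point is the proof by Vaira, Wu and Yang \cite[Proposition~3.1]{VWY} that the fractional Hartree quotient with a potential has no minimizer at the threshold level. They use a conformal map to put the center of mass of a supposed minimizer at the origin, and multiply the minimizer by $1+\varepsilon\varphi_i$, where the $\varphi_i$ are the coordinates of the sphere. The sum of the resulting second variations contradicts a spectral inequality. This argument descends from Hersch \cite{Hersch}, Druet \cite{Druet}, and Frank and Lieb \cite{FL1,FL2}, whose work is the closest to ours. We show that it can be carried out on Grassmann manifolds, and that it solves the problem above.

\subsection{Setting}
Let $r\geq1$, let $\F\in\{\R,\C,\HH\}$ and let $d=\dim_\R\F$. We consider the following spaces $V$, each with two parameters $h$ and $\beta$:
\[
\begin{array}{llll}
\text{(I)}& V=M_r(\F), & h=d/2,&\beta=d/2;\\[1mm]
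\text{(II)}& V=\{x\in M_r(\C):x^T=x\},\quad & h=1/2,&\beta=1;\\[1mm]
\text{(III)}& V=\{x\in M_r(\HH):x^*=-x\},\quad & h=1,&\beta=3/2.
\end{array}
\]
Put $\rho:=\beta+(r-1)h$, so that $\dim_\R V=2r\rho$. Lebesgue measure and the Fourier transform $\widehat f(\xi)=\int_Vf(x)e^{-2\pi i\langle x,\xi\rangle}dx$ refer to the scalar product $\langle x,\xi\rangle=\re\tr(x\xi^*)$. For a matrix $v$ with at least as many rows as columns, $\Delta(v)$ denotes the product of its singular values. Thus $\Delta(x)=|\det x|$ for real or complex square matrices. We set
\[
W(x):=\Delta(I+x^*x),\qquad \Gamma_V(z):=\prod_{j=0}^{r-1}\Gamma(z-jh).
\]
The Riesz distributions are defined for $\re z>(r-1)h$ by
\begin{equation}\label{eq:riesz}
R_z:=\pi^{r(z-\rho)}\frac{\Gamma_V(\rho)}{\Gamma_V(z)}\,\Delta(x)^{2(z-\rho)}dx,
\end{equation}
and for other $z$ by analytic continuation. By Lemma~\ref{lem:riesz}, for $0<\nu<\rho$ the distribution $R_\nu$ is a positive measure exactly when $\nu$ belongs to
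\[
\mathcal W:=\{h,2h,\dots,(r-1)h\}\cup\bigl((r-1)h,\rho\bigr).
\]
The measure $R_{kh}$ is carried by the matrices of rank $k$.

Let $\mathcal A$ be the group of affine maps $x\mapsto axa'+x_0$, where $x_0\in V$ and $a,a'\in GL_r(\F)$, with $a'=a^T$ in case (II) and $a'=a^*$ in case (III). The bubbles of exponent $t$ are
\[
\mathcal M_t:=\{\alpha\,(W\circ\tau)^{-t}:\ \alpha\in\C,\ \tau\in\mathcal A\}.
\]

The sphere is replaced by a compact manifold $X$. In case (I) it consists of all $r$-dimensional subspaces of $\F^{2r}$. In cases (II) and (III) it consists of those which are isotropic for the form
\[
v^T\begin{pmatrix}0&I\\-I&0\end{pmatrix}w,\qquad\text{respectively}\qquad v^*\begin{pmatrix}0&I\\I&0\end{pmatrix}w .
\]
Let $G$ be the group of all $g\in GL_{2r}(\F)$ with $\Delta(g)=1$ which, in cases (II) and (III), preserve this form. Let $K$ be its subgroup of unitary matrices, and let $d\omega$ be the $K$-invariant probability measure on $X$. Under $K$, the space $L^2(X)$ splits into irreducible subspaces $\mathcal H_m$ indexed by the partitions $m=(m_1\geq\dots\geq m_r\geq0)$; see Lemma~\ref{lem:spherical}. We write $F_m$ for the component of $F$ in $\mathcal H_m$, so that $F_0=\int_XF\,d\omega$. Finally, put
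\begin{equation}\label{eq:mu}
\mu_m(z):=\prod_{j=1}^r\prod_{i=0}^{m_j-1}\frac{\rho-(j-1)h+i-z}{\rho-(j-1)h+i+z},\qquad \re z\geq0 .
\end{equation}

\subsection{Main results}

\begin{thm}[Best constant, optimizers and stability]\label{thm:main}
Let $\nu\in\mathcal W$ and $p=\frac{2\rho}{2\rho-\nu}$. The Fourier transform extends to a bounded map from $L^p(V)$ to $L^2(R_\nu)$, and
\begin{equation}\label{eq:main}
\int_V|\widehat f|^2dR_\nu\leq C_\nu\|f\|_p^2,\qquad
C_\nu:=\frac{\Gamma_V(2\rho)}{\Gamma_V(2\rho-\nu)}\left(\frac{\Gamma_V(\rho)}{\Gamma_V(2\rho)}\right)^{\nu/\rho}.
\end{equation}
Equality holds if and only if $f\in\mathcal M_{2\rho-\nu}$. Moreover, there is $c=c(V,\nu)>0$ such that, for all $f\in L^p(V)$,
\[
C_\nu\|f\|_p^2-\int_V|\widehat f|^2dR_\nu\geq c\inf_{f_*\in\mathcal M_{2\rho-\nu}}\|f-f_*\|_p^2 .
\]
\end{thm}

The continuous part of $\mathcal W$ gives the higher rank form of \eqref{eq:lieb}.

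\begin{cor}[Sharp Sobolev inequality]\label{cor:sobolev}
Let $0<s<\beta$ and $q=\frac{2\rho}{\rho-s}$. Let $u$ be a tempered distribution on $V$ such that $\widehat u$ is locally integrable and $\Delta^s\widehat u\in L^2(V)$. Then
\[
\int_V\Delta(2\pi\xi)^{2s}|\widehat u(\xi)|^2d\xi\geq
(4\pi)^{rs}\,\frac{\Gamma_V(\rho+s)}{\Gamma_V(\rho-s)}\left(\frac{\Gamma_V(\rho)}{\Gamma_V(2\rho)}\right)^{s/\rho}\|u\|_q^2,
\]
with equality if and only if $u\in\mathcal M_{\rho-s}$.
\end{cor}

The discrete part gives extension inequalities for determinantal varieties.

\begin{cor}[Sharp Fourier extension inequality]\label{cor:extension}
Let $1\leq k\leq r-1$ and $q=\frac{2\rho}{kh}$. For every $\phi\in L^2(R_{kh})$,
\[
\bigl\|(\phi\,dR_{kh})^\vee\bigr\|_q^2\leq C_{kh}\int_V|\phi|^2dR_{kh},
\]
with equality if and only if $(\phi\,dR_{kh})^\vee\in\mathcal M_{kh}$.
\end{cor}

We deduce these results from an inequality on $X$. If the columns of $v$ form a basis of $\omega\in X$, set
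\[
J(g,\omega):=\frac{\Delta(gv)^2}{\Delta(v)^2},\qquad g\in G .
\]
This number does not depend on the basis.

\begin{thm}[The inequality on the compact manifold]\label{thm:compact}
Let $\nu\in\mathcal W$, $s=\rho-\nu$ and $p=\frac{2\rho}{\rho+s}$. There is $c>0$ such that for every $F\in L^p(X)$ one can find $\alpha\in\C$ and $g\in G$ with
\[
\|F\|_p^2-\sum_m\mu_m(s)\|F_m\|_2^2\geq c\,\bigl\|F-\alpha J(g,\cdot)^{-\rho-s}\bigr\|_p^2 .
\]
The left-hand side vanishes for all functions $F=\alpha J(g,\cdot)^{-\rho-s}$.
\end{thm}

The limit $s\to0$ extends Beckner's logarithmic Sobolev inequality on the sphere \cite{Beckner}.

\begin{cor}[Sharp logarithmic Sobolev inequality]\label{cor:log}
If $F\in L^2(X)$ and $\|F\|_2=1$, then
\[
\int_X|F|^2\log|F|^2d\omega\leq2\rho\sum_m\Biggl(\sum_{j=1}^r\sum_{i=0}^{m_j-1}\frac1{\rho-(j-1)h+i}\Biggr)\|F_m\|_2^2,
\]
and the factor $2\rho$ cannot be lowered.
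\end{cor}

\subsection{Comments on the results}
\begin{enumerate}[label=(\alph*),leftmargin=*]
\item For $r=1$, Corollary~\ref{cor:sobolev} is Lieb's theorem in dimension $2\rho\leq4$. For $V=M_r(\R)$ and $\nu=\frac12$, the inequality of Theorem~\ref{thm:compact} without remainder is dual to the inequality of Busemann, Straus and Grinberg \cite{BS,Grinberg} for $r$-dimensional sections in $\R^{2r}$. We claim no novelty for these two cases.

\item Three obstacles appear when $r\geq2$. The sublevel sets of $\Delta$ have infinite measure, which rules out the usual symmetrization. Maximizing sequences may concentrate along submanifolds, so the existence of an optimizer is not clear in advance. Finally, multiplication by a coordinate links $\mathcal H_m$ to as many as $2r$ other spaces, whose contributions have different signs. We sum these contributions in closed form. We also average finite variations instead of differentiating at a maximizer, which removes the existence question and yields stability at the same time. In rank one, Hang and Wang \cite{HW} avoided the existence question by subcritical approximation.

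\item The exponent $q$ in Corollary~\ref{cor:extension} equals $\frac{2r}k$, $\frac{2r+2}k$ and $\frac{2r+1}k$ in cases (I), (II) and (III). It need not be an even integer, and in case (III) it never is.

\item We do not treat the exponents $\nu\notin\mathcal W$, for which the form is indefinite. Nor do we treat other matrix spaces or general light cones. The proof uses $\beta\geq h$, which fails for alternating matrices, for instance.
\end{enumerate}

\subsection{Organization of the paper}
Section~\ref{sec:lower} transfers the problem to $X$ and evaluates the quotient at the bubbles. Section~\ref{sec:upper1} provides the center of mass normalization and the spectral inequality, and Section~\ref{sec:upper2} combines them. The results stated above are proved in Section~\ref{sec:proofs}. The Appendix states the known formulas that we use and proves a summation identity.

\subsection{Notation}
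From now on $\nu\in\mathcal W$ is fixed, and
\[
s:=\rho-\nu,\qquad p:=\frac{2\rho}{\rho+s}\in(1,2),\qquad q:=\frac p{p-1}=\frac{2\rho}\nu .
\]
Constants $c,C$ and those implied by $O(\cdot)$ depend only on $V$ and $\nu$. The principal angles between $\omega,\eta\in X$ are denoted by $\theta_j(\omega,\eta)$, and $S(\omega,\eta):=\prod_{j=1}^r\sin\theta_j(\omega,\eta)$. We write $\pp$ for the space of Hermitian matrices in the Lie algebra of $G$, with the scalar product $\re\tr(HH')$, and $n:=\dim\pp$. The elements of $\pp$ have trace zero, and $G=K\exp\pp$.

\section{Proof of the lower bound}\label{sec:lower}

\subsection{The invariant form}
For $\re z\geq0$, let $A_z$ be the operator on $L^2(X)$ which acts on $\mathcal H_m$ as multiplication by $\mu_m(z)$. Each factor in \eqref{eq:mu} has modulus at most one. Hence $A_z$ is a family of contractions, strongly continuous for $\re z\geq0$ and holomorphic for $\re z>0$. By Lemma~\ref{lem:spherical}\,(ii),
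\begin{equation}\label{eq:kernel}
A_zF(\omega)=\frac1{\mathbf c(z)}\int_XS(\omega,\eta)^{2(z-\rho)}F(\eta)\,d\eta,\qquad \re z>(r-1)h,
\end{equation}
with $\mathbf c(z)$ as in \eqref{eq:selberg}. We define
\[
Q(F):=\int_XA_sF\,\overline F\,d\omega,\qquad F^g(\omega):=J(g,\omega)^{-\rho-s}F(g\omega).
\]
The identity $J(gg',\omega)=J(g,g'\omega)J(g',\omega)$ gives $(F^g)^{g'}=F^{gg'}$.

Let $\ell$ be the number of nonzero parts of a partition $m\neq0$. The numerators in \eqref{eq:mu} at $z=s$ are the numbers $\nu-(j-1)h+i$. Since $\nu\in\mathcal W$, it follows that
\begin{equation}\label{eq:sign}
\mu_m(s)>0\quad\text{if }\nu>(\ell-1)h,\qquad \mu_m(s)=0\quad\text{otherwise}.
\end{equation}
In particular $Q\geq0$.

\begin{lem}[Boundedness and invariance]\label{lem:invariance}
The operator $A_s$ is bounded from $L^p(X)$ to $L^q(X)$. For $F\in L^p(X)$ and $g\in G$,
\[
Q(F)=\sum_m\mu_m(s)\|F_m\|_2^2,\qquad \|F^g\|_p=\|F\|_p,\qquad Q(F^g)=Q(F).
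\]
\end{lem}

\begin{proof}
On the line $\re z=\rho$, formula \eqref{eq:kernel} gives $\|A_z\|_{L^1\to L^\infty}\leq|\mathbf c(z)|^{-1}$. This bound grows polynomially, by Stirling's formula. Since $A_z$ is a contraction of $L^2$ on the whole strip $0\leq\re z\leq\rho$ and $\frac1p=\frac12+\frac s{2\rho}$, Stein's interpolation theorem proves boundedness.

The series formula is clear for $F\in L^2$. For $F\in L^p$, apply it to the regularizations of $F$ by the heat semigroup of $X$, and use the continuity of $Q$ and monotone convergence.

The Jacobian of $g$ is $J(g,\cdot)^{-2\rho}$ by Lemma~\ref{lem:measure}, so $\|F^g\|_p=\|F\|_p$. If $v,w$ are bases of $\omega,\eta$, then
\begin{equation}\label{eq:S}
S(\omega,\eta)=\frac{\Delta([v\ w])}{\Delta(v)\Delta(w)}.
\end{equation}
Hence $S(g\omega,g\eta)^2J(g,\omega)J(g,\eta)=S(\omega,\eta)^2$. For smooth $F$ and $\re z>(r-1)h$, a change of variables in \eqref{eq:kernel} gives
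\[
A_z\bigl(J(g,\cdot)^{-\rho-z}\,F\circ g\bigr)=J(g,\cdot)^{-\rho+z}\,(A_zF)\circ g .
\]
By analytic continuation this holds at $z=s$. Multiplying by $\overline{F^g}$ and integrating gives $Q(F^g)=Q(F)$, and density completes the proof.
\end{proof}

Since $Q(1)=1$, we have
\begin{equation}\label{eq:Lambda}
1\leq\Lambda:=\sup\{Q(F):\|F\|_p=1\}<\infty .
\end{equation}

\subsection{Transfer to the matrix space}
We identify $x\in V$ with the span of the columns of $\binom xI$.

\begin{Prop}[Equivalence of the two quotients]\label{prop:transfer}
For $f\in C_c^\infty(V)$, let $F:=W^{\rho+s}f$, and let $Z$ be as in Lemma~\ref{lem:measure}. Then
\begin{equation}\label{eq:transfer}
\|f\|_p^2=Z^{2/p}\|F\|_p^2,\qquad \int_V|\widehat f|^2dR_\nu=C_\nu Z^{2/p}Q(F).
\end{equation}
Consequently the Fourier transform extends to a bounded map $L^p(V)\to L^2(R_\nu)$, and \eqref{eq:transfer} holds on $L^p(V)$. The set $\mathcal M_{\rho+s}$ corresponds to the functions $F=\alpha1^g$ with $\alpha\in\C$ and $g\in G$. In particular, its elements give equality in \eqref{eq:main}.
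\end{Prop}

\begin{proof}
The first identity follows from $dx=ZW^{2\rho}d\omega$. By \eqref{eq:S} we have $\Delta(x-y)^2=S(x,y)^2W(x)W(y)$. Thus \eqref{eq:riesz}, \eqref{eq:kernel} and \eqref{eq:selberg} give, for $\re z>(r-1)h$,
\[
\int_V(R_z*f)\overline f\,dx=\pi^{r(z-\rho)}Z^2\frac{\Gamma_V(2\rho)}{\Gamma_V(\rho+z)}\int_XA_z(W^{\rho+z}f)\,W^{\rho+z}\overline f\,d\omega .
\]
Both sides are holomorphic for $\re z>0$, so we may take $z=s$. The left-hand side becomes $\int|\widehat f|^2dR_\nu$, because $\widehat R_s=R_\nu$. Since $2-2/p=\nu/\rho$, the constant on the right becomes $C_\nu Z^{2/p}$.

As $K$ is transitive on $X$, every element of $G$ is a product $kg$ with $k\in K$ and $g$ block upper triangular. Moreover $J(kg,\cdot)=J(g,\cdot)$. If $g$ has blocks $g_{11},g_{12},g_{22}$, then
\[
J(g,x)=\Delta(g_{22})^2\,\frac{W(\tau x)}{W(x)},\qquad \tau x:=(g_{11}x+g_{12})g_{22}^{-1}.
\]
The maps $\tau$ obtained in this way are exactly the elements of $\mathcal A$. This identifies $\mathcal M_{\rho+s}$, and Lemma~\ref{lem:invariance} gives $Q(1^g)=\|1^g\|_p^2=1$.
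\end{proof}

\section{Proof of the upper bound I: center of mass and spectral gap}\label{sec:upper1}

Let $P_\omega$ be the orthogonal projection of $\F^{2r}$ onto $\omega$, and put
\[
\Phi(\omega):=\frac{2P_\omega-I}{\sqrt{2r}} .
\]
This is a unit vector of $\pp$, as one sees first at $x=0$ and then everywhere by $K$-equivariance. Its coordinates $\Phi_1,\dots,\Phi_n$ in an orthonormal basis replace the coordinates of the sphere. They satisfy
\begin{equation}\label{eq:coordinates}
\sum_{i=1}^n\Phi_i(\omega)\Phi_i(\eta)=\frac1r\sum_{j=1}^r\cos2\theta_j(\omega,\eta).
\end{equation}
If $v$ is an orthonormal basis of $\omega$ and $H\in\pp$, then $J(e^{\varepsilon H},\omega)$ is the product of the eigenvalues of $v^*e^{2\varepsilon H}v$. Since $\tr H=0$, we obtain
\begin{equation}\label{eq:dJ}
J(e^{\varepsilon H},\omega)=1+\varepsilon\sqrt{2r}\,\langle H,\Phi(\omega)\rangle+O(\varepsilon^2),\qquad |H|\leq1 .
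\end{equation}
Differentiating the identity $\int_XJ(e^{\varepsilon H},\omega)^{-2\rho}d\omega=1$ shows that $\int_X\Phi\,d\omega=0$.

\subsection{The center of mass}
We call $F\in L^p(X)$ \emph{balanced} if $\int_X|F|^p\Phi\,d\omega=0$. The next statement is a version of the lemmas of Hersch \cite{Hersch} and of Bourguignon, Li and Yau \cite{BLY}.

\begin{Prop}[Balancing]\label{prop:balance}
If $\|F\|_p=1$, then $F^g$ is balanced for some $g\in G$.
\end{Prop}

\begin{proof}
Let $d\lambda:=|F|^pd\omega$ and $\Theta(g):=\int_X\log J(g,\omega)\,d\lambda(\omega)$. This function is continuous and left $K$-invariant. We claim that $\Theta(e^H)\to\infty$ as $|H|\to\infty$ in $\pp$.

Let $L(H)$ be the sum of the $r$ largest eigenvalues of $H$. As $\tr H=0$, there is $c_*>0$ with $L(H)\geq c_*|H|$. The corresponding eigenvectors can be chosen to span an element $\omega_H$ of $X$. This is clear in case (I). In the other cases, $H$ is $K$-conjugate to $\operatorname{diag}(-D,D)$ with $D\geq0$ diagonal. Orthogonal projection onto $\omega_H$ commutes with $H$ and does not increase singular values. Therefore
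\[
J(e^H,\omega)\geq e^{2L(H)}\prod_{j=1}^r\cos^2\theta_j(\omega,\omega_H).
\]
We also have the trivial bound $J(e^H,\omega)\geq e^{-2r|H|}$.

For $t\in(0,1)$, let $E_H$ be the set where the product of squared cosines is less than $t$. Its $d\omega$-measure does not depend on $H$ and tends to zero with $t$. Since $\lambda$ is absolutely continuous, we can fix $t$ so that $\lambda(E_H)\leq\min\{\frac12,\frac{c_*}{4r}\}$ for all $H$. Then
\[
\Theta(e^H)\geq c_*|H|+\log t-\tfrac12c_*|H|,
\]
which proves the claim.

Hence $\Theta$ has a minimum point $g_0$. The cocycle identity gives
\[
\Theta(e^{\varepsilon H}g_0)=\Theta(g_0)+\int_X\log J(e^{\varepsilon H},g_0\omega)\,d\lambda(\omega).
\]
By \eqref{eq:dJ}, it follows that $\int_X\Phi(g_0\omega)\,d\lambda(\omega)=0$. The image of $\lambda$ under $g_0$ is $|F^g|^pd\omega$ with $g=g_0^{-1}$, so $F^g$ is balanced.
\end{proof}

\subsection{The spectral inequality}
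The following proposition takes the place of the Frank--Lieb inequality used in \cite{VWY}.

\begin{Prop}[Spectral gap]\label{prop:gap}
There is $\delta>0$ such that every $F\in L^p(X)$ with $\int_XF\,d\omega=0$ satisfies
\[
\sum_{i=1}^nQ(\Phi_iF)\geq(p-1+\delta)\,Q(F).
\]
\end{Prop}

\begin{proof}
By density we may assume $F\in L^2(X)$. We use the numbers $b$, $c_j$, $y_j$ and $w(m,m')$ of Lemma~\ref{lem:spherical}, and set
\[
\sigma:=s+\tfrac12,\qquad \gamma:=b+\sigma-h=\beta-h+s,\qquad \kappa:=h(2\sigma-h).
\]
Since $\beta\geq h$, we have $\gamma>0$.

\emph{Step 1: diagonalization.}
Let $B$ be an operator with a smooth $K$-invariant kernel. By \eqref{eq:coordinates}, the kernel of $\sum_i\Phi_iB\Phi_i$ is the kernel of $B$ multiplied by $\varphi_{(1,0,\dots,0)}$. Its eigenvalues are therefore computed by \eqref{eq:pieri}. The products $\Phi_iY$ with $Y\in\mathcal H_m$ span a finite-dimensional $K$-invariant space, so on $\mathcal H_m$ we may replace $A_s$ by a finite rank truncation. We conclude that $\sum_i\Phi_iA_s\Phi_i$ acts on $\mathcal H_m$ by
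\[
\widetilde\mu_m:=\sum_{m'}w(m,m')\mu_{m'}(s).
\]
It suffices to show that $\widetilde\mu_m\geq(p-1+\delta)\mu_m(s)$ for $m\neq0$. Since $Q\geq0$, we always have $\widetilde\mu_m\geq0$, so we may assume $\mu_m(s)>0$.

Let $\ell\geq1$ be the number of nonzero parts of $m$. By \eqref{eq:sign} we have $\nu>(\ell-1)h$, which says that $\sigma<c_\ell+1$. Hence
\begin{equation}\label{eq:ybig}
y_j\geq c_j+1>\sigma\qquad\text{for }j\leq\ell .
\end{equation}
Whenever $m\pm e_j$ is a partition, \eqref{eq:mu} gives
\[
\frac{\mu_{m\pm e_j}(s)}{\mu_m(s)}=1-\frac{2s}{\sigma\pm y_j}.
\]
The weights $w(m,m')$ add up to one. With $T$ as in Lemma~\ref{lem:sum}, we obtain
\[
\widetilde\mu_m=\bigl(1-2sT(m)\bigr)\mu_m(s).
\]
The case $\ell=0$ of that lemma gives $T(0)=(\gamma+rh)^{-1}=(\rho+s)^{-1}$, so $1-2sT(0)=p-1$. It remains to bound $T(0)-T(m)$ from below by a positive constant.

\emph{Step 2: monotonicity.}
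By \eqref{eq:ybig} and Lemma~\ref{lem:sum},
\begin{equation}\label{eq:T}
rT(m)=\frac{r-\ell+\gamma(c_\ell-\sigma)\,\Pi_\ell(u_1,\dots,u_\ell)}{\gamma+(r-\ell)h},\qquad u_j=\frac1{y_j^2-\sigma^2}>0 .
\end{equation}
Here $\Pi_\ell(0)=0$ and $\partial_j\Pi_\ell=\prod_{k\leq\ell,\,k\neq j}(1+\kappa u_k)$. If $y\geq b$ and $y>\sigma$, then $y>|\sigma-h|$, because $b>h-\sigma$. Therefore
\[
1+\frac\kappa{y^2-\sigma^2}=\frac{y^2-(\sigma-h)^2}{y^2-\sigma^2}>0 .
\]
Thus, on the region where all $y_j\geq b$ and $y_j>\sigma$, the quantity $\Pi_\ell$ is strictly decreasing in each $y_j$. It tends to zero as all $y_j\to\infty$, so it is also positive there.

\emph{Step 3: conclusion.}
If $c_\ell\leq\sigma$, then \eqref{eq:T} and $\gamma>0$ give
\[
T(m)\leq\frac{r-\ell}{r\bigl(\gamma+(r-\ell)h\bigr)}<\frac1{\gamma+rh}=T(0).
\]
If $c_\ell>\sigma$, then Lemma~\ref{lem:sum} applies with this same $\ell$ to the zero partition, and also to the partition $1^\ell$ with $\ell$ parts equal to one. Step~2 then yields
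\[
T(m)\leq T(1^\ell)<T(0).
\]
In both cases the middle term depends only on $\ell\in\{1,\dots,r\}$, so the gap is uniform in $m$.
\end{proof}

\section{Proof of the upper bound II: an averaged expansion}\label{sec:upper2}

We now multiply a balanced function by $1^g$, with $g$ close to the identity. To first order this is the variation by a coordinate function used in \cite{VWY}. Its higher order terms make the comparison exact on constants, so all errors are quadratic in the distance from the constants.

\begin{Prop}[Estimate for balanced functions]\label{prop:estimate}
There are $\vartheta,c>0$ such that every balanced $F$ with $\|F\|_p=1$ satisfies
\[
\Lambda-Q(F)+\vartheta\bigl(1-Q(F)\bigr)\geq c\,\|F-F_0\|_p^2 .
\]
\end{Prop}

\begin{proof}
Write $F':=F-F_0$, so that $Q(F)=|F_0|^2+Q(F')$. Let $\E$ denote the average over $H$ in the unit sphere of $\pp$. For small $\varepsilon>0$, put
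\[
\psi_H:=J(e^{\varepsilon H},\cdot)^{-\rho-s}.
\]
We shall expand both sides of
\begin{equation}\label{eq:compare}
\E\,Q(\psi_HF)\leq\Lambda\,\E\|\psi_HF\|_p^2 .
\end{equation}

\emph{Step 1: the multipliers.}
Lemma~\ref{lem:invariance} gives $Q(\psi_H)=\|\psi_H\|_p=1$. We also have $\psi_{kHk^{-1}}(k\omega)=\psi_H(\omega)$ for $k\in K$. Hence the function $\E\psi_H^p$ is constant, and so
\begin{equation}\label{eq:partition}
\E\psi_H^p\equiv1 .
\end{equation}
Let $a_*:=\sqrt{2r}\,(\rho+s)$. By smoothness and \eqref{eq:dJ},
\[
\psi_H=1-\varepsilon a_*\langle H,\Phi\rangle+\varepsilon^2\chi_H+O(\varepsilon^3)
\]
uniformly in $H$ and $\omega$, with bounded real functions $\chi_H$. Since $\E\langle H,\Phi\rangle^2=1/n$, the coefficient of $\varepsilon^2$ in \eqref{eq:partition} gives
\[
\E\chi_H\equiv-\frac{(p-1)a_*^2}{2n}.
\]

\emph{Step 2: the numerator.}
The map $Y\mapsto\E\int_XA_s(\psi_HY)\psi_H\,d\omega$ is a bounded $K$-invariant linear functional on $L^p(X)$. It is therefore a multiple of $\int_XY\,d\omega$, and it vanishes at $F'$. It follows that
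\[
\E\,Q(\psi_HF)=|F_0|^2+\E\,Q(\psi_HF').
\]
Step~1, the relation $\E H=0$ and the boundedness of $A_s$ give
\[
\E\,Q(\psi_HF')=Q(F')+\frac{a_*^2\varepsilon^2}n\Bigl(\sum_{i=1}^nQ(\Phi_iF')-(p-1)Q(F')\Bigr)+O\bigl(\varepsilon^3\|F'\|_p^2\bigr).
\]
Set $\vartheta:=\delta a_*^2\varepsilon^2/n$. Proposition~\ref{prop:gap} yields
\begin{equation}\label{eq:numerator}
\E\,Q(\psi_HF)\geq Q(F)+\vartheta Q(F')-C\varepsilon^3\|F'\|_p^2 .
\end{equation}

\emph{Step 3: the denominator.}
We have $\|\psi_HF\|_p^p=1+\zeta_H$, where
\[
\zeta_H:=\int_X(|F|^p-1)\psi_H^p\,d\omega .
\]
By \eqref{eq:partition}, $\E\zeta_H=0$. Because $F$ is normalized and balanced, the function $|F|^p-1$ is orthogonal to $1$ and to every $\Phi_i$. Only the terms of order $\varepsilon^2$ and higher in $\psi_H^p$ contribute, so
\[
|\zeta_H|\leq C\varepsilon^2\bigl\||F|^p-1\bigr\|_1 .
\]
Next, $1-|F_0|^p=\int_X(|F|^p-|F_0|^p)\,d\omega$ and $|F_0|\leq1$. H\"older's inequality gives
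\[
\bigl\||F|^p-1\bigr\|_1\leq2\bigl\||F|^p-|F_0|^p\bigr\|_1\leq C\|F'\|_p .
\]
For small $\varepsilon$ we have $|\zeta_H|\leq\frac12$, and Taylor's formula gives
\begin{equation}\label{eq:denominator}
\E\|\psi_HF\|_p^2=\E(1+\zeta_H)^{2/p}\leq1+C\varepsilon^4\|F'\|_p^2 .
\end{equation}

\emph{Step 4: conclusion.}
Since $\Lambda<\infty$, the estimates \eqref{eq:compare}, \eqref{eq:numerator} and \eqref{eq:denominator} imply
\[
\Lambda-Q(F)\geq\vartheta Q(F')-C\varepsilon^3\|F'\|_p^2 .
\]
The convexity inequality of Ricard and Xu \cite{RX} states, on any probability space and for $1<p\leq2$, that
\[
\|F\|_p^2\geq|F_0|^2+(p-1)\|F-F_0\|_p^2 .
\]
Thus $Q(F')=Q(F)-|F_0|^2\geq Q(F)-1+(p-1)\|F'\|_p^2$, and
\[
\Lambda-Q(F)+\vartheta\bigl(1-Q(F)\bigr)\geq\bigl((p-1)\vartheta-C\varepsilon^3\bigr)\|F'\|_p^2 .
\]
As $\vartheta$ is a fixed positive multiple of $\varepsilon^2$, the last coefficient is positive for a sufficiently small $\varepsilon$, chosen independently of $F$.
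\end{proof}

\section{Proofs of Theorems~\ref{thm:main} and \ref{thm:compact} and of the corollaries}\label{sec:proofs}

\begin{proof}[Proof of Theorem~\ref{thm:compact}]
We may assume $\|F\|_p=1$. By Proposition~\ref{prop:balance}, choose $g$ so that $F^g$ is balanced, and let $\alpha:=\int_XF^g\,d\omega$. Proposition~\ref{prop:estimate} and Lemma~\ref{lem:invariance} give
\[
\Lambda+\vartheta-(1+\vartheta)Q(F)\geq c\,\|F^g-\alpha\|_p^2=c\,\bigl\|F-\alpha1^{g^{-1}}\bigr\|_p^2 .
\]
Taking the supremum over $F$, we get $(1+\vartheta)\Lambda\leq\Lambda+\vartheta$. With \eqref{eq:Lambda}, this shows that $\Lambda=1$. The displayed inequality is then the assertion, with constant $c/(1+\vartheta)$. The last statement of the theorem follows from Lemma~\ref{lem:invariance}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Apply Theorem~\ref{thm:compact} to $F=W^{\rho+s}f$ and use Proposition~\ref{prop:transfer}, noting that $\rho+s=2\rho-\nu$. This gives \eqref{eq:main} and the stability estimate. Equality in \eqref{eq:main} holds exactly when $F=\alpha1^g$, that is, when $f\in\mathcal M_{2\rho-\nu}$.
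\end{proof}

\begin{proof}[Proof of Corollaries~\ref{cor:sobolev} and \ref{cor:extension}]
For $\nu\in\mathcal W$, let $\mathcal F:L^p(V)\to L^2(R_\nu)$ be the Fourier transform. Its adjoint $\mathcal F^*\phi=(\phi\,dR_\nu)^\vee$ is injective and has squared norm $C_\nu$.

Suppose that $\phi\neq0$ attains this norm, and put $u=\mathcal F^*\phi$ and $f=|u|^{q-2}u$. Then
\[
\|u\|_q\|f\|_p=\int_V\phi\,\overline{\mathcal Ff}\,dR_\nu\leq\|\phi\|_{L^2(R_\nu)}\|\mathcal Ff\|_{L^2(R_\nu)},
\]
so $f$ is an optimizer of \eqref{eq:main}. Since $(2\rho-\nu)(p-1)=\nu$, we get $u=|f|^{p-2}f\in\mathcal M_\nu$. Conversely, if $f\neq0$ is an optimizer, then $\mathcal Ff$ attains the norm of $\mathcal F^*$. The equality case of H\"older's inequality shows that $\mathcal F^*\mathcal Ff$ is a nonzero multiple of $|f|^{p-2}f$. Hence every element of $\mathcal M_\nu$ occurs. Taking $\nu=kh$ proves Corollary~\ref{cor:extension}.

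For $0<s<\beta$ we have $dR_\nu=k_\nu\Delta^{-2s}d\xi$, where $k_\nu=\pi^{-rs}\Gamma_V(\rho)/\Gamma_V(\rho-s)$. The distributions in Corollary~\ref{cor:sobolev} are exactly those of the form $u=\mathcal F^*\phi$, and
\[
\int_V\Delta^{2s}|\widehat u|^2d\xi=k_\nu\int_V|\phi|^2dR_\nu .
\]
The best constant is therefore $(2\pi)^{2rs}k_\nu/C_\nu$, which equals the stated value.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:log}]
Suppose first that $F$ has finitely many components. The inequality $\sum_m\mu_m(s)\|F_m\|_2^2\leq\|F\|_p^2$ holds for $0<s<\beta$ and becomes an equality at $s=0$. At that point,
\[
\mu_m'(0)=-\sum_{j=1}^r\sum_{i=0}^{m_j-1}\frac2{\rho-(j-1)h+i},\qquad
\frac d{ds}\|F\|_p^2=-\frac1\rho\int_X|F|^2\log|F|^2d\omega .
\]
Comparing the derivatives proves the inequality. Truncation and Fatou's lemma extend it to all $F$.

By \eqref{eq:coordinates} and Lemma~\ref{lem:spherical}, the $\Phi_i$ belong to $\mathcal H_{(1,0,\dots,0)}$. Choose $\Phi_i\neq0$ and normalize $1+\varepsilon\Phi_i$. Both sides of the inequality are then $2\varepsilon^2\|\Phi_i\|_2^2+o(\varepsilon^2)$, which proves optimality.
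\end{proof}

\appendix
\section{Basic computations}

The first three lemmas are known results, written in our normalization.

\begin{lem}[Riesz distributions, see \cite{BSZ}]\label{lem:riesz}
The family \eqref{eq:riesz} extends to an entire family of tempered distributions. It satisfies $R_z(e^{-\pi|x|^2})=1$ and $\widehat R_z=R_{\rho-z}$. The distribution $R_z$ is a positive measure if and only if
\[
z\in\{0,h,\dots,(r-1)h\}\cup\bigl((r-1)h,\infty\bigr).
\]
For $0\leq k\leq r-1$, the measure $R_{kh}$ is carried by the matrices of rank $k$.
\end{lem}

\begin{lem}[Integration on $X$, see \cite{Helgason,BSZ,OP}]\label{lem:measure}
The group $K$ is transitive on $X$, and $X\setminus V$ is a null set. On $V$,
\[
d\omega=Z^{-1}W(x)^{-2\rho}dx,\qquad Z=\pi^{r\rho}\frac{\Gamma_V(\rho)}{\Gamma_V(2\rho)} .
\]
The Jacobian of $g\in G$ with respect to $d\omega$ is $J(g,\cdot)^{-2\rho}$. For fixed $\omega$, the variables $t_j=\sin^2\theta_j(\omega,\cdot)$ have joint density proportional to
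\[
\prod_{i<j}|t_i-t_j|^{2h}\prod_j\bigl(t_j(1-t_j)\bigr)^{\beta-1}.
\]
Consequently, for $\re z>(r-1)h$, Selberg's integral gives
\begin{equation}\label{eq:selberg}
\mathbf c(z):=\int_XS(\omega,\eta)^{2(z-\rho)}d\eta=\frac{\Gamma_V(z)\Gamma_V(2\rho)}{\Gamma_V(\rho)\Gamma_V(\rho+z)} .
\end{equation}
\end{lem}

The restricted roots of the symmetric space $X$ are $\pm e_i\pm e_j$, with multiplicity $2h$, and $\pm2e_j$, with multiplicity $2\beta-1$. For parts (i) and (ii) below we refer to \cite{Helgason,Sahi,Zhang,OP}. Part (iii) is the Pieri formula for the minuscule weight $e_1$; see \cite{Vretare,vDE}.

\begin{lem}[Spherical functions]\label{lem:spherical}
\leavevmode
\begin{enumerate}[label=\textnormal{(\roman*)},leftmargin=*]
\item The space $L^2(X)$ is the orthogonal sum of pairwise inequivalent irreducible $K$-modules $\mathcal H_m$. The zonal kernel $\varphi_m(\omega,\eta)$ of $\mathcal H_m$, normalized by $\varphi_m(\omega,\omega)=1$, is the symmetric Jacobi polynomial of index $m$ in the variables $\cos2\theta_j$. In particular, $\varphi_{(1,0,\dots,0)}=\frac1r\sum_j\cos2\theta_j$. An integrable $K$-invariant kernel $B$ acts on $\mathcal H_m$ by the scalar $\int_XB(\omega,\eta)\varphi_m(\omega,\eta)\,d\eta$.

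\item For $\re z>(r-1)h$, the kernel $S^{2(z-\rho)}$ acts on $\mathcal H_m$ by $\mathbf c(z)\mu_m(z)$.

\item Put $b:=\beta-\frac12$, $c_j:=b+(r-j)h$ and $y_j:=m_j+c_j$. Then
\begin{equation}\label{eq:pieri}
\varphi_{(1,0,\dots,0)}\,\varphi_m=\sum_{m'}w(m,m')\varphi_{m'},
\end{equation}
where $m'$ runs over the partitions of the form $m\pm e_j$, and
\begin{equation}\label{eq:w}
w(m,m\pm e_j)=\frac1{2r}\,\frac{y+b}y\prod_{k\neq j}\frac{(y+h)^2-y_k^2}{y^2-y_k^2},\qquad y=\pm y_j .
\end{equation}
If $b=m_r=0$, the factor $(y+b)/y$ in $w(m,m+e_r)$ is read as $2$, which is its value for every $b>0$.
\end{enumerate}
\end{lem}

Evaluating \eqref{eq:pieri} on the diagonal gives $\sum_{m'}w(m,m')=1$. We now prove the identity used in Proposition~\ref{prop:gap}.

\begin{lem}[Summation formula]\label{lem:sum}
Let $\sigma>0$ satisfy $\gamma:=b+\sigma-h>0$, and put $\kappa:=h(2\sigma-h)$. Let $0\leq\ell\leq r$, and let $m$ be a partition with $m_j=0$ for $j>\ell$ and $y_j>\sigma$ for $j\leq\ell$. Define
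\[
T(m):=\sum\frac{w(m,m\pm e_j)}{\sigma\pm y_j},
\]
where the sum runs over the partitions $m\pm e_j$. Then
\[
rT(m)=\frac{r-\ell+\gamma(c_\ell-\sigma)\,\Pi_\ell(u_1,\dots,u_\ell)}{\gamma+(r-\ell)h},
\]
where
\[
u_j:=\frac1{y_j^2-\sigma^2},\qquad \Pi_\ell:=\frac1\kappa\Bigl(\prod_{j\leq\ell}(1+\kappa u_j)-1\Bigr).
\]
Here $\Pi_\ell$ is understood as a polynomial in $\kappa$, and $\Pi_0=0$.
\end{lem}

\begin{proof}
Keep $m$ and $h$ fixed and regard $b$ and $\sigma$ as variables. Under the hypotheses, both sides are continuous at the given $(b,\sigma)$, with the convention of Lemma~\ref{lem:spherical} if $b=0$. We may therefore assume that $b>0$ and that $(b,\sigma)$ is generic.

The expression \eqref{eq:w} then vanishes whenever $m\pm e_j$ is not a partition. Indeed, in that case $y+h=y_{j-1}$, or $y+h=-y_{j+1}$, or $y+b=0$. Hence we may sum over all $2r$ choices of $y=\pm y_j$.

Consider the rational function
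\[
\mathcal R(z):=\frac{z+b}{2z+h}\Biggl(\prod_{k=1}^r\frac{(z+h)^2-y_k^2}{z^2-y_k^2}-1\Biggr).
\]
It vanishes at infinity. It is regular at $z=-h/2$, because the product equals one there. Its residue at $\pm y_j$ is $rh\,w(m,m\pm e_j)$. Evaluating its partial fraction expansion at $z=-\sigma$, we find
\[
rT(m)=\frac{b-\sigma}\kappa\Biggl(\prod_{k=1}^r(1+\kappa u_k)-1\Biggr).
\]
For $k>\ell$ we have $y_k=c_k$, and these factors telescope:
\[
\prod_{k>\ell}(1+\kappa u_k)=\prod_{k>\ell}\frac{(c_k-\sigma+h)(c_k+\sigma-h)}{(c_k-\sigma)(c_k+\sigma)}
=\frac{c_\ell-\sigma}{b-\sigma}\cdot\frac\gamma{\gamma+(r-\ell)h}.
\]
The remaining factors have product $1+\kappa\Pi_\ell$. The formula now follows from
\[
\gamma(c_\ell-\sigma)-(b-\sigma)\bigl(\gamma+(r-\ell)h\bigr)=(r-\ell)\kappa .\qedhere
\]
\end{proof}

\end{document}
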